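\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\wdeg}{\mathrm{wdeg}}

\title{Optimal Approximation of Maximum Weight $b$-Matchings\\ in Sliding Windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study maximum weight $b$-matchings in the sliding-window model, where the graph consists of the $L$ most recent edges of an adversarially ordered stream. For integer weights in $[1,W]$, we give a deterministic $2+\varepsilon$ approximation using $2^{O(1/\varepsilon)}\cdot B\log(2W)$ words, where $B$ is the sum of the capacities ($B=n$ for ordinary matchings). The best ratio previously known in semi-streaming space was $3+\varepsilon$, even for unweighted matchings, for which it dates back to Crouch, McGregor, and Stubbs~\cite{CMS13}. The ratio $2+\varepsilon$ was known with $\tilde O(\sqrt{nL})$ memory~\cite{ADKN23}. By the recent lower bound of Assadi, Jiang, and Xiang~\cite{AJX26}, the constant $2$ is optimal. We also obtain a $2+\varepsilon$ approximation for minimum weight vertex cover in the same model.

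Our sparsifiers resemble the weighted edge-degree constrained subgraphs of Huang and Sellier~\cite{HS22}, with convex constraints on a vector in place of their two defining properties on weighted degrees. These sparsifiers can be averaged. Using the discrete Hilbert transform, we show that in any long sequence of them, some average of more recent ones can stand in for an older one.
\end{abstract}

\paragraph*{Keywords} Maximum weight matching, $b$-matching, vertex cover, streaming, sliding window

\section{Introduction}

Finding a large matching with little memory is one of the oldest questions about graph streams. We define a sparsifier for weighted $b$-matchings that can be averaged, and we use it to determine the best approximation ratio achievable when old edges expire.

\paragraph*{Structural Result for Relaxed Edge-Degree Constrained Subgraphs}

We work with multi-graphs without self-loops on a set $V$ of $n$ vertices, and identify a graph with its set of edges. An edge $e=(u,v,w)$ has an integer weight $w(e)=w\in[1,W]$. Each vertex $v$ has an integer capacity $b_v\geq 1$, and $B=\sum_v b_v$. A \emph{$b$-matching} is a set of edges with at most $b_v$ edges at each vertex $v$. We write $M_F$ for a maximum weight $b$-matching in $F$, and $\wdeg_H(v)$ for the total weight of the edges of $H$ at $v$.

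The \emph{edge-degree constrained subgraph} (EDCS) is due to Bernstein and Stein~\cite{BS15}. We recall its weighted version.

\begin{definition}[from Huang and Sellier~\cite{HS22}]\label{def:edcs}
Let $\beta\geq 3$ and $\beta^-\leq\beta-2$ be integers. A subgraph $H$ of $G$ is a $(\beta,\beta^-)$-$w$-$b$-EDCS if the quantity $\wdeg_H(u)/b_u+\wdeg_H(v)/b_v$ is
\begin{enumerate}[(i)]
\item at most $\beta\cdot w$ for each edge $(u,v,w)\in H$;
\item at least $\beta^-\cdot w$ for each edge $(u,v,w)\in G\setminus H$.
\end{enumerate}
\end{definition}

Huang and Sellier use K\H{o}nig--Egerv\'ary duality to show that, for suitable parameters, such a subgraph contains a $2-\frac1{2W}+\varepsilon$ approximation. In their work, the weighted degrees of a sparse subgraph play two roles. After scaling, they are small enough to be paid for by the edges that are kept (Property~(i)), and large enough to form a dual solution, that is, a weighted vertex cover, for the edges that are discarded (Property~(ii)). Our sparsifier has a vector with the same two roles, but we do not require the vector to be the actual degree vector of $H$.

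As in~\cite{HS22}, we split each vertex $v$ into \emph{copies} $v_1,\dots,v_{b_v}$. Let $V'$ be the set of all copies. A \emph{profile} is a vector $d\in\mathbb R_{\geq0}^{V'}$ with $d(v_1)\geq\dots\geq d(v_{b_v})$ for every $v$. We use the following notation.
\begin{itemize}
\item For $T\subseteq V'$, $d(T)=\sum_{x\in T}d(x)$. The \emph{mass} of $d$ is $|d|=d(V')$. The coordinate-wise minimum of two vectors is $d\wedge a$.
\item For a $b$-matching $O$, $a^O$ is the profile in which $a^O(v_r)$ is the $r$-th largest weight among the edges of $O$ at $v$, or $0$ if there are fewer than $r$ of them. Thus $|a^O|=2w(O)$.
\item For $T\subseteq V'$, $M_{H,T}$ is a maximum weight $b$-matching in $H$ once the capacity of each vertex has been reduced by its number of copies in $T$.
\end{itemize}
Throughout the paper, $0<\delta\leq 1/20$ is an accuracy parameter, and
\[
m=\lceil e^{60/\delta}\rceil,\qquad h=\sum_{k=1}^m\frac1k\geq\frac{60}{\delta},\qquad \lambda_k=\frac1{kh}\quad(1\leq k\leq m).
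\]
The coefficients $\lambda_k$ sum to $1$.

\begin{definition}\label{def:relaxed}
Let $H$ and $F$ be sets of edges, $d$ a profile, and $\gamma,\eta\geq0$. The pair $(H,d)$ is a \emph{$(\gamma,\eta)$-relaxed EDCS} of $F$ if:
\begin{enumerate}[(i)]
\item for every $T\subseteq V'$, $\quad w(M_{H,T})+d(T)\geq\left(\frac12-\gamma\right)|d|$;
\item for every $b$-matching $O\subseteq F$, $\quad w(O)\leq(1+\delta)\left(|d\wedge a^O|+\eta|d|\right)$.
\end{enumerate}
\end{definition}

Property~(i) does not involve $F$, Property~(ii) does not involve $H$, and each defines a convex set of profiles. For small parameters they imply that $w(M_H)$ is at least about half of $w(M_F)$. Our structural result says that, along a decreasing chain of edge sets, the sparsifiers of smaller sets can somewhere be combined into a sparsifier of a larger one.

\begin{theorem}\label{thm:merge}
Let $F_1\supseteq\dots\supseteq F_{3m}$ be sets of edges and $R>0$. For each $i$, let $(H_i,d_i)$ be a $(\gamma,0)$-relaxed EDCS of $F_i$ with $R/2\leq|d_i|\leq R$. Then there is an index $j\in\{m+1,\dots,2m\}$ such that
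\[
H=\bigcup_{k=1}^mH_{j+k},\qquad d=\sum_{k=1}^m\lambda_k\,d_{j+k}
\]
form a $(\gamma,\delta)$-relaxed EDCS of $F_{j-1}$. Such an index can be computed from the numbers $|d_i\wedge d_{i'}|$ alone.
\end{theorem}

The length $3m$ of the chain does not depend on the graph, the weights, or the capacities.

\paragraph*{Algorithmic Results in Sliding Windows}

In the \emph{sliding-window} model~\cite{DGIM02}, edges $e_1,e_2,\dots$ arrive in an arbitrary order. Edges at different positions are regarded as distinct. Write $G[s,t]=\{e_s,\dots,e_t\}$. After reading $e_t$, the algorithm must be able to report a solution for the \emph{window} $G[\max(1,t-L+1),t]$. A word has $O(\log(BWL))$ bits. For ordinary matchings the target is \emph{semi-streaming} space~\cite{FKMSZ05}, namely $\tilde O(n)$, where $\tilde O$ hides polylogarithmic factors.

Without expiration, the greedy algorithm has ratio $2$. With expiration, Crouch, McGregor, and Stubbs~\cite{CMS13} obtained $3+\varepsilon$ for unweighted matchings in 2013. Alexandru, Dvo\v{r}\'ak, Konrad, and Naidu~\cite{ADKN23} extended this ratio to weighted matchings. They also reached $2+\varepsilon$ with $\tilde O(\sqrt{nL})$ memory, which is $\tilde O(n^{3/2})$ for windows of length $n^2$. To our knowledge, it has remained open whether any constant below $3$ is possible in semi-streaming space. We show that expiration costs essentially nothing in the ratio.

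\begin{theorem}\label{thm:main}
For every $0<\varepsilon\leq1$, there is a deterministic sliding-window algorithm that maintains a $2+\varepsilon$ approximation of the maximum weight $b$-matching using $2^{O(1/\varepsilon)}\cdot B\log(2W)$ words. It takes time $2^{O(1/\varepsilon)}\cdot\mathrm{poly}(B,\log W)$ per edge.
\end{theorem}

For unweighted matchings and fixed $\varepsilon$, the memory is $O(n)$ words, proportional to the size of a perfect matching. For weighted matchings with $W$ and $L$ polynomial in $n$, the choice $\varepsilon=1/\log\log n$ gives the ratio $2+o(1)$ in semi-streaming space.

A window of length $n^2$ can hold any simple graph entirely. Hence the following result shows that the constant $2$ in Theorem~\ref{thm:main} cannot be improved.

\begin{theorem}[Assadi, Jiang, and Xiang~\cite{AJX26}]
No single-pass semi-streaming algorithm for maximum matching achieves a constant approximation ratio smaller than $2$ with constant probability.
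\end{theorem}

Our method also applies to the covering problem. Here the best earlier ratio we know of is $3+\varepsilon$, for unit costs~\cite{Sub21}.

\begin{theorem}\label{thm:cover}
Suppose that the vertices have given integer costs in $[1,W]$. For every $0<\varepsilon\leq1$, there is a deterministic sliding-window algorithm that maintains a $2+\varepsilon$ approximation of the minimum cost vertex cover using $2^{O(1/\varepsilon)}\cdot n\log(nW)$ words.
\end{theorem}

\begin{remark}
Our memory is exponential in $1/\varepsilon$, whereas that of the $3+\varepsilon$ approximations of~\cite{CMS13,ADKN23} is polynomial in $1/\varepsilon$. Appendix~\ref{app:tight} shows that the geometric lemma we use requires this dependence. We do not know whether the problem itself does.
\end{remark}

\paragraph*{Technical Overview}

The $3+\varepsilon$ approximations follow the smooth histogram method of Braverman and Ostrovsky~\cite{BO07}. They start a streaming algorithm at every position, called a \emph{checkpoint}, and delete a checkpoint when the runs around it have nearly equal values. However, two runs of equal value may cover different vertices, and later edges can exploit the difference. We cannot instead wait for two runs with nearly equal profiles, because exponentially many profiles can be pairwise far apart.

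We therefore compare an \emph{average of earlier} profiles with an \emph{average of later} ones. Consider a gap between checkpoints. The earlier average covers every edge in the gap, but it is paid for by edges that expire too soon. The later average is paid for by edges that outlive the gap, but it has no reason to cover the gap. If the two are close, the later average has both qualities. It then serves as the initial state of a new run, which we call a \emph{bridge}, and this run handles all windows that begin in the gap.

To find two close averages, we view $|d\wedge a|$ as an inner product. With the coefficients $\lambda_k$, the difference between the averages on the two sides of a checkpoint is a truncated Hilbert transform divided by $h\approx\ln m$. This transform has bounded norm, so the difference is small somewhere (Section~\ref{sec:merge}). As in~\cite{HS22}, we then compare the optimum with a dual solution that misses some edges, and bound the missed weight by a quadratic estimate. Finally, bridges are built only from the runs of checkpoints and never from other bridges, so errors do not accumulate (Section~\ref{sec:window}).

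\paragraph*{Related Work}

For weighted matchings in sliding windows, the first constant ratio~\cite{CMS13} was improved to $6+\varepsilon$~\cite{CS14}, then to $3.5+\varepsilon$~\cite{BBM21} and $3+\varepsilon$~\cite{ADKN23}. Krauthgamer and Reitblat~\cite{KR22} extended smooth histograms to several graph problems, including vertex cover.

Without expiration, Paz and Schwartzman~\cite{PS19} obtained $2+\varepsilon$ for weighted matchings by a local-ratio rule. Ghaffari and Wajc~\cite{GW19} simplified the analysis and reduced the memory, and Huang and Sellier~\cite{HS21} extended the rule to $b$-matchings with $b_v$ queues per vertex. Our Algorithm~\ref{alg:run} is the rule from these papers. What we add about it is that it may be started from any relaxed EDCS. In random-order streams, the EDCS underlies the algorithms of~\cite{Ber20,HS22,HW24}, and the ratio $1+\varepsilon$ has recently been attained~\cite{FHM26}.

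The geometric fact we use (Lemma~\ref{lem:hilbert}) is classical in substance. Qualitatively it belongs to James's theory of super-reflexive spaces~\cite{Jam72}, and the Hilbert transform plays the same role in the study of triangular truncation~\cite{KP70}. We are not aware of an earlier use of it for sliding windows.

\section{Relaxed EDCS for Weighted $b$-Matchings}\label{sec:relaxed}

We first make the relation between Definitions~\ref{def:edcs} and~\ref{def:relaxed} precise for ordinary matchings.

\begin{proposition}
Let $G$ be a simple graph with unit capacities, and let $H$ be a $(\beta,\beta^-)$-$w$-$b$-EDCS of $G$ with $\beta\leq(1+\delta)\beta^-$. Set $d=\wdeg_H/\beta$. Then $(H,d)$ is a $(0,0)$-relaxed EDCS of $G\setminus H$.
\end{proposition}

\begin{proof}
If $(u,v,w)$ is a lightest edge of $H$ at $v$, then $w+\deg_H(v)\cdot w\leq\beta w$. So $H$ has maximum degree at most $\beta-1$, and by Vizing's theorem it is a union of $\beta$ matchings. The edges of $H$ avoiding $T$ weigh at least $\beta(|d|/2-d(T))$ in total, which gives Property~(i). Each edge $(u,v,w)\in G\setminus H$ satisfies
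\[
w/(1+\delta)\leq\min(d(u)+d(v),w)\leq\min(d(u),w)+\min(d(v),w).
\]
Summing over a matching gives Property~(ii).
\end{proof}

The approximation guarantee of a relaxed EDCS follows directly from the definition.

\begin{proposition}\label{prop:ratio}
If $(H,d)$ is a $(\gamma,\eta)$-relaxed EDCS of $F$ with $\gamma<1/2$, then
\[
w(M_F)\leq(1+\delta)(1+\eta)|d|\leq\frac{(1+\delta)(1+\eta)}{1/2-\gamma}\cdot w(M_H).
\]
\end{proposition}

\begin{proof}
Use Property~(ii) with $O=M_F$ and $|d\wedge a^O|\leq|d|$, and then Property~(i) with $T=\emptyset$.
\end{proof}

We now show how to maintain a relaxed EDCS as edges arrive. A \emph{run} starts from a pair $(H_0,d_0)$, with an empty queue $Q(x)$ for each copy $x\in V'$, and processes edges with Algorithm~\ref{alg:run}. The queues have length at most
\[
\kappa=\lceil\log_{1+\delta}(1/\delta)\rceil\geq 2/\delta.
\]
The \emph{size} of a pair is its number of edges plus its number of non-zero coordinates. The size of a run also counts the entries of its queues.

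\begin{algorithm}[h]
\caption{Processing an edge $e=(u,v,w)$ in a run with current pair $(H,d)$}\label{alg:run}
\begin{algorithmic}[1]
\State $x\gets u_{b_u}$, $y\gets v_{b_v}$ \Comment{copies of smallest value}
\If{$w>(1+\delta)(d(x)+d(y))$} \Comment{$e$ is \emph{underfull}}
  \State $g(e)\gets w-d(x)-d(y)$ \Comment{the \emph{gain} of $e$}
  \State insert $e$ in $H$
  \For{$z\in\{x,y\}$}
    \State $d(z)\gets d(z)+g(e)$; append $e$ to $Q(z)$
    \If{$Q(z)$ has more than $\kappa$ entries}
      \State pop its oldest entry, and remove that edge from $H$ if it is still there
    \EndIf
  \EndFor
  \State sort the copies of $u$ and of $v$ by non-increasing value, each queue following its value
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:run}
Let $(H_0,d_0)$ be a $(\gamma,\eta)$-relaxed EDCS of $F_0$. Suppose that a run starts from this pair and processes a sequence $C$ of edges outside $F_0\cup H_0$. Then its final pair $(H,d)$ is a $(\gamma+\delta,\eta)$-relaxed EDCS of $F_0\cup C$, with $H\subseteq H_0\cup C$ and $|d|\geq|d_0|$. The size of the run exceeds that of $(H_0,d_0)$ by at most $3\kappa\min(|d|,B)$.
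\end{lemma}

\begin{proof}
Clearly $H\subseteq H_0\cup C$, and the mass never decreases. Let $D$ be the set of edges that the run inserts and later removes, and let $g(D)$ be their total gain.

\begin{claim}\label{claim:dropped}
We have $g(D)\leq\delta|d|$.
\end{claim}

\begin{proof}
Follow one queue and its value through the sorting steps. Suppose that some entry is popped from it. Let $\sigma$ be its value just after the last such entry was appended. The gains of all entries popped from this queue sum to at most $\sigma$. After that moment $\kappa$ more entries are appended. Each multiplies the value by at least $1+\delta$, because an underfull edge has $g(e)>\delta(d(x)+d(y))$. Hence $\sigma$ is at most $\delta$ times the final value. Summing over the queues proves the claim.
\end{proof}

\emph{Property (i).} Let $d_i$ be the profile after the first $i$ edges of $C$. Among these $i$ edges, let $D_i$ be those in $D$, and let $H_i$ consist of $H_0$ and those that are inserted and do not belong to $D$. We prove by induction that, for all $T\subseteq V'$,
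\begin{equation}\label{eq:pay}
w(M_{H_i,T})+d_i(T)\geq\frac{|d_i|}2-\gamma|d_0|-g(D_i).
\end{equation}
The case $i=0$ is our hypothesis, and an edge that is not underfull changes nothing. The family of inequalities~\eqref{eq:pay} is invariant under permuting the values of the copies of a vertex, so we may ignore the sorting step.

Let the $i$-th edge $e$ be underfull, with copies $x$ and $y$. The mass grows by $2g(e)$. If $e\in D$, the right-hand side is unchanged and the left-hand side does not decrease. If $e\notin D$, the right-hand side grows by $g(e)$, and there are two cases.
\begin{itemize}
\item If $T$ contains $x$ or $y$, then $d_i(T)\geq d_{i-1}(T)+g(e)$, which suffices.
\item Otherwise let $T'=T\cup\{x,y\}$. Adding $e$ to $M_{H_{i-1},T'}$ respects the capacities left by $T$. As $w(e)=d_{i-1}(x)+d_{i-1}(y)+g(e)$, we get
\[
w(M_{H_i,T})+d_i(T)\geq w(M_{H_{i-1},T'})+d_{i-1}(T')+g(e),
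\]
and we apply the induction hypothesis to $T'$.
\end{itemize}
At the end of $C$ we have $H_i=H$. Then~\eqref{eq:pay}, Claim~\ref{claim:dropped}, and $|d_0|\leq|d|$ give Property~(i) with parameter $\gamma+\delta$.

\emph{Property (ii).} For non-negative sequences $(p_r)$ and $(q_r)$ of the same length,
\begin{align*}
\sum_r\min(p_r,q_r)&=\int_0^\infty\#\{r:p_r>\tau\text{ and }q_r>\tau\}\,\mathrm d\tau\\
&\leq\int_0^\infty\min\big(\#\{r:p_r>\tau\},\#\{r:q_r>\tau\}\big)\,\mathrm d\tau,
\end{align*}
with equality if both are non-increasing. So sorting both sequences cannot decrease $\sum_r\min(p_r,q_r)$.

We again use induction. Let $e=(u,v,w)$ be the $i$-th edge of $C$, let $x,y$ be as in Line~1, and let $\hat d$ be the vector after processing $e$ but before sorting. Whether or not $e$ is underfull, we have $\hat d(x)+\hat d(y)\geq w/(1+\delta)$. Therefore
\begin{equation}\label{eq:new-edge}
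\min(\hat d(x),w)+\min(\hat d(y),w)\geq\frac{w}{1+\delta}.
\end{equation}
Let $O$ be a $b$-matching made of edges of $F_0$ and of the first $i$ edges of $C$. If $e\notin O$, then $|d_i\wedge a^O|\geq|\hat d\wedge a^O|\geq|d_{i-1}\wedge a^O|$.

If $e\in O$, let $O^-=O\setminus\{e\}$. It has fewer than $b_u$ edges at $u$ and fewer than $b_v$ edges at $v$, so $a^{O^-}$ vanishes at $x$ and $y$. Let $\hat a$ be obtained by setting these two coordinates to $w$. Sorting $\hat a$ gives $a^O$, and sorting $\hat d$ gives $d_i$. By~\eqref{eq:new-edge},
\[
|d_i\wedge a^O|\geq|\hat d\wedge\hat a|\geq|d_{i-1}\wedge a^{O^-}|+\frac{w}{1+\delta}.
\]
In both cases Property~(ii) follows from the induction hypothesis and $|d_i|\geq|d_{i-1}|$.

\emph{Size.} An underfull edge has $g(e)>\delta w/(1+\delta)\geq\delta/2$. So each queue entry was created together with an increase of at least $\delta/2$ in the mass. The number of queue entries is therefore at most $\min(2|d|/\delta,\kappa B)\leq\kappa\min(|d|,B)$. Each edge of $H\setminus H_0$ has a queue entry, and each value that has become non-zero has a non-empty queue. The bound follows.
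\end{proof}

\section{Averaging Relaxed EDCSes}\label{sec:merge}

This section proves Theorem~\ref{thm:merge}. We begin with its geometric part.

\begin{lemma}\label{lem:hilbert}
Let $z_1,\dots,z_{3m}$ be vectors in a real inner product space, with $\|z_i\|^2\leq R$ for all $i$. Then there is $j\in\{m+1,\dots,2m\}$ such that
\[
\Big\|\sum_{k=1}^m\lambda_k\,(z_{j-k}-z_{j+k})\Big\|\leq\frac{15\sqrt R}{h}.
\]
\end{lemma}

\begin{proof}
Set $z_i=0$ for all other integers $i$, and let $Y_j=\sum_{k=1}^m(z_{j-k}-z_{j+k})/k$ for $j\in\mathbb Z$. We claim that
\begin{equation}\label{eq:parseval}
\sum_{j\in\mathbb Z}\|Y_j\|^2\leq4(1+\pi)^2\sum_{j\in\mathbb Z}\|z_j\|^2.
\end{equation}
By taking coordinates in an orthonormal basis of the span of the $z_i$, it suffices to prove this for real numbers. In that case, with $\mathbf i=\sqrt{-1}$,
\[
\sum_jY_j\,e^{\mathbf ij\theta}=2\mathbf i\,\Big(\sum_{k=1}^m\frac{\sin k\theta}{k}\Big)\sum_jz_j\,e^{\mathbf ij\theta}.
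\]
The sum of sines has absolute value at most $1+\pi$ (Appendix~\ref{app:sine}), so Parseval's identity gives~\eqref{eq:parseval}.

The right-hand side of~\eqref{eq:parseval} is at most $12(1+\pi)^2mR\leq225\,mR$. Hence one of the $m$ indices $j\in\{m+1,\dots,2m\}$ has $\|Y_j\|\leq15\sqrt R$. Dividing by $h$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
For a profile $a$, let $\psi(a)\in L^2(V'\times\mathbb R_{\geq0})$ be the indicator function of the set $\{(x,\tau):\tau<a(x)\}$, with counting measure on $V'$ and Lebesgue measure on $\mathbb R_{\geq0}$. Then
\[
\langle\psi(a),\psi(a')\rangle=|a\wedge a'|\qquad\text{and}\qquad\|\psi(a)\|^2=|a|.
\]
Choose $j\in\{m+1,\dots,2m\}$ minimizing the norm of
\[
\Delta=\sum_{k=1}^m\lambda_k\big(\psi(d_{j-k})-\psi(d_{j+k})\big).
\]
This norm is determined by the numbers $|d_i\wedge d_{i'}|$. By Lemma~\ref{lem:hilbert}, $\|\Delta\|\leq15\sqrt R/h$. Define $H$ and $d$ as in the statement. An average of profiles is a profile, and $|d|\geq R/2$.

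For Property~(i), fix $T\subseteq V'$. For every $k$ we have $H\supseteq H_{j+k}$, and so
\[
w(M_{H,T})+d_{j+k}(T)\geq\Big(\frac12-\gamma\Big)|d_{j+k}|.
\]
Averaging these inequalities with the coefficients $\lambda_k$ gives Property~(i) for $(H,d)$.

For Property~(ii), fix a $b$-matching $O\subseteq F_{j-1}$ and write $a=a^O$. Then $O\subseteq F_{j-k}$ for all $1\leq k\leq m$, so $w(O)\leq(1+\delta)|d_{j-k}\wedge a|$ for all these $k$. In particular $w(O)\leq2R$, and thus $\|\psi(a)\|=\sqrt{2w(O)}\leq2\sqrt R$. We obtain
\begin{align*}
\frac{w(O)}{1+\delta}&\leq\sum_{k=1}^m\lambda_k|d_{j-k}\wedge a|
=\sum_{k=1}^m\lambda_k|d_{j+k}\wedge a|+\langle\Delta,\psi(a)\rangle\\
&\leq|d\wedge a|+\frac{30R}{h}\\
&\leq|d\wedge a|+\delta|d|.
\end{align*}
The second line uses the concavity of the minimum and the Cauchy--Schwarz inequality. The third uses $R\leq2|d|$ and $h\geq60/\delta$.
\end{proof}

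\section{Application to $b$-Matchings in Sliding Windows}\label{sec:window}

Set $\delta=1/\lceil20/\varepsilon\rceil$. We describe a data structure that, at time $t$, can answer a query for $G[s,t]$ for \emph{any} $s\leq t$. The length $L$ will be used only to keep positions small.

The structure keeps a set of positions, called checkpoints. Each checkpoint $s$ owns a run that started from $(\emptyset,0)$ and has processed $e_s,\dots,e_t$. The \emph{class} of the checkpoint is $\lfloor\log_2|d|\rfloor$, where $d$ is the current profile of this run. Two consecutive checkpoints $p<q$ with $q>p+1$ have one more run between them, their bridge. Algorithm~\ref{alg:window} gives the details.

\begin{algorithm}[h]
\caption{Maintaining a $b$-matching for every suffix of the stream}\label{alg:window}
\begin{algorithmic}[1]
\Procedure{Update}{$e_t$}
  \State make $t$ a checkpoint, with a run starting from $(\emptyset,0)$
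  \State process $e_t$ in the run of every checkpoint and in every bridge
  \While{some class $c$ contains at least $3m$ checkpoints}
    \State choose checkpoints $s_1<\dots<s_{3m}$ of class $c$
    \State apply Theorem~\ref{thm:merge} to their pairs with $R=2^{c+1}$, obtaining $j$ and $(H,d)$
    \State let $p$ and $q$ be the predecessor and successor of $s_j$ among all checkpoints
    \State delete the checkpoint $s_j$, its run, and any bridges of $(p,s_j)$ and $(s_j,q)$
    \State start a run from $(H,d)$ as the bridge of $(p,q)$
  \EndWhile
\EndProcedure
\Procedure{Query}{$s$}
  \If{$s$ is a checkpoint}
    \State let $(H,d)$ be the pair of its run
  \Else
    \State let $(H,d)$ be the pair of the bridge of the consecutive checkpoints $p<s<q$
  \EndIf
  \State \Return $M_H$
\EndProcedure
\end{algorithmic}
\end{algorithm}

The first edge processed by the run of a checkpoint is underfull, so its mass is at least $2$. No coordinate of any run ever exceeds $W$: an updated coordinate equals $d(x)+g(e)=w-d(y)\leq W$, and averaging preserves this bound. Hence the classes lie between $1$ and $\log_2(BW)$. The loop terminates because each iteration deletes a checkpoint.

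\begin{lemma}\label{lem:invariant}
After the update for $e_t$, the following properties hold.
\begin{enumerate}
\item The positions $1$ and $t$ are checkpoints, and every class has fewer than $3m$ checkpoints.
\item The pair $(H,d)$ of a checkpoint $s$ is a $(\delta,0)$-relaxed EDCS of $G[s,t]$, with $H\subseteq G[s,t]$.
\item Any consecutive checkpoints $p<q$ with $q>p+1$ have a bridge. Its pair $(H,d)$ is a $(2\delta,\delta)$-relaxed EDCS of $G[p,t]$, with $H\subseteq G[q,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A deleted checkpoint is never the first or the last one. Together with the stopping condition of the loop, this gives the first property.

The pair $(\emptyset,0)$ is a $(0,0)$-relaxed EDCS of the empty set, so Lemma~\ref{lem:run} gives the second property. That property already holds when the loop begins. Thus the hypotheses of Theorem~\ref{thm:merge} are met in Line~6, with $F_i=G[s_i,t]$ and $\gamma=\delta$.

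For the third property, note that a new checkpoint $t>1$ directly follows the checkpoint $t-1$. A gap can therefore arise only from a deletion, and Line~9 gives it a bridge. The bridge is kept as long as both $p$ and $q$ are checkpoints. Suppose that it was created at time $t_0$, from $s_1<\dots<s_{3m}$ and the index $j$. Then $s_{j-1}\leq p$ and $q\leq s_{j+1}$. By Theorem~\ref{thm:merge}, its starting pair is a $(\delta,\delta)$-relaxed EDCS of $G[s_{j-1},t_0]$, and hence of the subset $G[p,t_0]$. The edges of this pair lie in $G[s_{j+1},t_0]\subseteq G[q,t_0]$. Since then the bridge has processed exactly $e_{t_0+1},\dots,e_t$, so Lemma~\ref{lem:run} completes the proof.
\end{proof}

We next bound the memory.

\begin{lemma}\label{lem:size}
After each update, the total size of all runs is $O(m^2\kappa\cdot B\log(2W))$.
\end{lemma}

\begin{proof}
Consider a checkpoint $q$ with profile $d'$. By Lemma~\ref{lem:run}, its run has size at most $3\kappa\min(|d'|,B)$. We charge to $q$ the bridge $(H,d)$ that ends at $q$, if there is one. By Lemma~\ref{lem:invariant} and Proposition~\ref{prop:ratio},
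\[
\Big(\frac12-2\delta\Big)|d|\leq w(M_H)\leq w(M_{G[q,t]})\leq(1+\delta)|d'|,
\]
so $|d|\leq3|d'|$. The starting pair of the bridge was formed from the pairs of $m$ checkpoints, each of mass at most $R\leq2|d|$ at that time. Its size is at most the sum of their sizes. By Lemma~\ref{lem:run} again, the bridge has size at most $3\kappa(m+1)\min(2|d|,B)$.

A checkpoint of class $c$ is therefore charged $O(m\kappa\min(2^c,B))$ in total. There are fewer than $3m$ checkpoints in each class, and
\[
\sum_{1\leq c\leq\log_2(BW)}\min(2^c,B)=O(B\log(2W)).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider a query $s$ at time $t$. By Lemma~\ref{lem:invariant}, the pair $(H,d)$ used for the answer satisfies $H\subseteq G[s,t]$, and it is a $(2\delta,\delta)$-relaxed EDCS of a superset of $G[s,t]$. So $M_H$ is a $b$-matching in $G[s,t]$. As $\delta\leq\varepsilon/20\leq1/20$, Proposition~\ref{prop:ratio} gives
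\[
w(M_{G[s,t]})\leq\frac{(1+\delta)^2}{1/2-2\delta}\cdot w(M_H)\leq(2+16\delta)\cdot w(M_H)\leq(2+\varepsilon)\cdot w(M_H).
\]

To keep positions small, we start a new copy of the structure every $L$ edges and discard it after it has read $2L$ edges. At most two copies are alive at a time, and the window is always a suffix of the stream read by one of them. An edge and its position then take $O(1)$ words.

We store only non-zero coordinates and non-empty queues. The profiles of checkpoints are integral. Each $\lambda_k$ is a multiple of $1/N$, where $N=m!\,h$ is an integer. Since bridges are formed only from checkpoints, their coordinates are always multiples of $1/N$ in $[0,W]$. Each of them fits exactly in $O(m\log m)$ words. As $m,\kappa\leq2^{O(1/\varepsilon)}$, Lemma~\ref{lem:size} gives the stated memory bound between updates.

The bound also holds during an update, if we implement it as follows. There are $O(m\log(BW))$ runs, and Line~3 increases the size of each by $O(1)$. The choices made in the loop depend only on the profiles of checkpoints, and each choice needs $\mathrm{poly}(m)$ words of workspace. In the loop we merely record, for each new bridge, the $m$ checkpoints that define it. When the loop ends, we build the new bridges that have survived, and then free the deleted runs. Up to a constant factor, the peak memory is the memory before the update, plus the memory after it, plus $\mathrm{poly}(m)\log(BW)$ words.

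Finally, the loop has $O(m\log(BW))$ iterations, each taking time $\mathrm{poly}(m,B,\log W)$. A query computes one maximum weight $b$-matching on stored edges, which takes polynomial time.
\end{proof}

\section{Application to Vertex Covers in Sliding Windows}\label{sec:cover}

In this section the edges are unweighted, and each vertex $v$ has an integer cost $c(v)\in[1,W]$. Let $\mathrm{vc}(F)$ be the minimum cost of a vertex cover of $F$. Weighted degrees again serve as a dual solution.

\begin{definition}
A vector $\ell\in\mathbb R_{\geq0}^V$ is a \emph{load vector} of $F$ if $\ell\leq c$ and there are numbers $g(e)\geq0$, for $e\in F$, with $\ell(v)=\sum_{e\ni v}g(e)$ for all $v$. Its set of \emph{tight} vertices is $U(\ell)=\{v:\ell(v)=c(v)\}$.
\end{definition}

The load vectors of $F$ form a convex set, and they are also load vectors of every superset of $F$. For a vertex cover $S$ of $F$ we have $\sum_eg(e)\leq\ell(S)\leq c(S)$. Writing $|\ell|=\ell(V)$, we get
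\begin{equation}\label{eq:weak}
|\ell|\leq2\,\mathrm{vc}(F).
\end{equation}
A run now holds a load vector and follows the rule of Bar-Yehuda and Even~\cite{BE81}: on an edge $(u,v)$, it adds $\min(c(u)-\ell(u),\,c(v)-\ell(v))$ to both $\ell(u)$ and $\ell(v)$. The result is a load vector of the enlarged edge set. Loads never decrease, and the tight vertices cover every edge that the run has processed.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We use Algorithm~\ref{alg:window} with these runs and the same $\delta$. The run of a checkpoint starts from $\ell=0$, and its class is $\lfloor\log_2|\ell|\rfloor$, where $2\leq|\ell|\leq nW$. A query at a checkpoint $s$ returns $U(\ell)$. This is a vertex cover of $G[s,t]$ of cost at most $|\ell|\leq2\,\mathrm{vc}(G[s,t])$.

It remains to define the bridges. Let $\ell_1,\dots,\ell_{3m}$ be the load vectors of the checkpoints chosen in Line~5 at some time $t_0$, so that $R/2\leq|\ell_i|\leq R$. Consider the linear map
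\[
z(\ell)=\left(\Big(\frac{\ell(v)}{\sqrt{c(v)}}\Big)_{v\in V},\ \frac{\ell(V)}{\sqrt R}\right)\in\mathbb R^{n+1}.
\]
Since $\ell_i\leq c$, we have $\|z(\ell_i)\|^2\leq2R$. Lemma~\ref{lem:hilbert} gives an index $j$ such that the averages $\ell^-=\sum_k\lambda_k\ell_{j-k}$ and $\ell^+=\sum_k\lambda_k\ell_{j+k}$ satisfy
\[
\|z(\ell^-)-z(\ell^+)\|\leq15\sqrt{2R}/h.
\]
We delete $s_j$. The bridge between its neighbors $p$ and $q$ is a run starting from $\ell^+$. It also stores the sets $U_k=U(\ell_{j-k})$ for $1\leq k\leq m$, each of which covers $G[p,t_0]$.

Consider a query $s$ with $p<s<q$ at a time $t\geq t_0$ when this bridge is alive. Let $\ell\geq\ell^+$ be its current vector, which is a load vector of $G[q,t]$, and let $T=U(\ell)$. Every set $U_k\cup T$ covers $G[p,t]\supseteq G[s,t]$, and we return the cheapest one. Its cost is at most
\[
\sum_{k=1}^m\lambda_k\,c(U_k\cup T)\leq c(T)+\ell^-(V\setminus T)\leq|\ell|+(\ell^--\ell^+)(V\setminus T).
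\]
Here we used $c(U_k\setminus T)\leq\ell_{j-k}(V\setminus T)$, then $c(T)=\ell(T)$ and $\ell^+\leq\ell$.

The last term equals $\langle z(\ell^-)-z(\ell^+),\zeta\rangle$, where $\zeta$ has coordinate $-\sqrt{c(v)}$ for $v\in T$, coordinate $0$ for $v\notin T$, and last coordinate $\sqrt R$. As $R\leq2|\ell^+|\leq2|\ell|$, we have $\|\zeta\|^2=c(T)+R\leq3|\ell|$. By the Cauchy--Schwarz inequality, that term is at most
\[
\frac{15\sqrt{4|\ell|}}{h}\cdot\sqrt{3|\ell|}\leq\frac{60|\ell|}{h}\leq\delta|\ell|.
\]
By~\eqref{eq:weak}, the answer costs at most $2(1+\delta)\,\mathrm{vc}(G[q,t])\leq(2+\varepsilon)\,\mathrm{vc}(G[s,t])$.

There are $O(m\log(nW))$ runs at any moment. Each stores $n$ multiples of $1/N$ in $[0,W]$ and at most $m$ sets of vertices. The squared norms used to choose $j$ are rational, and can be computed exactly in $\mathrm{poly}(m)\cdot n$ words. Positions are handled as in the proof of Theorem~\ref{thm:main}. This gives the memory bound.
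\end{proof}

\begin{thebibliography}{99}

\bibitem{ADKN23}
C.-M. Alexandru, P. Dvo\v{r}\'ak, C. Konrad, and K. K. Naidu.
Improved weighted matching in the sliding window model. In \emph{STACS}, 2023.

\bibitem{AJX26}
S. Assadi, M. Jiang, and M. Xiang.
Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.

\bibitem{BE81}
R. Bar-Yehuda and S. Even.
A linear-time approximation algorithm for the weighted vertex cover problem. \emph{J. Algorithms}, 2(2), 1981.

\bibitem{Ber20}
A. Bernstein.
Improved bounds for matching in random-order streams. In \emph{ICALP}, 2020.

\bibitem{BS15}
A. Bernstein and C. Stein.
Fully dynamic matching in bipartite graphs. In \emph{ICALP}, 2015.

\bibitem{BBM21}
L. Biabani, M. de Berg, and M. Monemizadeh.
Maximum-weight matching in sliding windows and beyond. In \emph{ISAAC}, 2021.

\bibitem{BO07}
V. Braverman and R. Ostrovsky.
Smooth histograms for sliding windows. In \emph{FOCS}, 2007.

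\bibitem{CMS13}
M. S. Crouch, A. McGregor, and D. Stubbs.
Dynamic graphs in the sliding-window model. In \emph{ESA}, 2013.

\bibitem{CS14}
M. S. Crouch and D. M. Stubbs.
Improved streaming algorithms for weighted matching, via unweighted matching. In \emph{APPROX/RANDOM}, 2014.

\bibitem{DGIM02}
M. Datar, A. Gionis, P. Indyk, and R. Motwani.
Maintaining stream statistics over sliding windows. \emph{SIAM J. Comput.}, 31(6), 2002.

\bibitem{FHM26}
A. Farhadi, M. Hajiaghayi, and M. Mahdavi.
Maximum-weight matching in random-order streams: A one-pass $(1-\epsilon)$-approximation. arXiv:2611.17248, 2026.

\bibitem{FKMSZ05}
J. Feigenbaum, S. Kannan, A. McGregor, S. Suri, and J. Zhang.
On graph problems in a semi-streaming model. \emph{Theor. Comput. Sci.}, 348(2--3), 2005.

\bibitem{GW19}
M. Ghaffari and D. Wajc.
Simplified and space-optimal semi-streaming $(2+\epsilon)$-approximate matching. In \emph{SOSA}, 2019.

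\bibitem{HW24}
D. Hashemi and W. Wrzos-Kaminska.
Weighted matching in the random-order streaming and robust communication models. arXiv:2408.15434, 2024.

\bibitem{HS21}
C.-C. Huang and F. Sellier.
Semi-streaming algorithms for submodular function maximization under $b$-matching constraint. In \emph{APPROX/RANDOM}, 2021.

\bibitem{HS22}
C.-C. Huang and F. Sellier.
Maximum weight $b$-matchings in random-order streams. In \emph{ESA}, 2022.

\bibitem{Jam72}
R. C. James.
Some self-dual properties of normed linear spaces. In \emph{Symposium on Infinite-Dimensional Topology}, Annals of Mathematics Studies 69, 1972.

\bibitem{KR22}
R. Krauthgamer and D. Reitblat.
Almost-smooth histograms and sliding-window graph algorithms. \emph{Algorithmica}, 84, 2022.

\bibitem{KP70}
S. Kwapie\'n and A. Pe{\l}czy\'nski.
The main triangle projection in matrix spaces and its applications. \emph{Studia Math.}, 34, 1970.

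\bibitem{PS19}
A. Paz and G. Schwartzman.
A $(2+\epsilon)$-approximation for maximum weight matching in the semi-streaming model. \emph{ACM Trans. Algorithms}, 15(2), 2019.

\bibitem{Sub21}
S. K. C. Nalam Venkata Subrahmanya.
Vertex cover in the sliding window model. Master's thesis, Rutgers University, 2021.

\end{thebibliography}

\appendix

\section{A Bound on Sums of Sines}\label{app:sine}

For completeness, we prove the classical estimate used in Lemma~\ref{lem:hilbert}.

\begin{proposition}
For all $m\geq1$ and all real $\theta$, $\left|\sum_{k=1}^m\frac{\sin k\theta}{k}\right|\leq1+\pi$.
\end{proposition}

\begin{proof}
The sum is odd and $2\pi$-periodic in $\theta$, so we may assume $0<\theta\leq\pi$. Let $q=\lfloor1/\theta\rfloor$. Each term with $k\leq q$ has absolute value at most $\theta$, so these terms contribute at most $1$. For every $r>q$,
\[
\Big|\sum_{k=q+1}^r\sin k\theta\Big|=\frac{\left|\cos\left((q+\tfrac12)\theta\right)-\cos\left((r+\tfrac12)\theta\right)\right|}{2\sin(\theta/2)}\leq\frac{\pi}{\theta}.
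\]
Since $1/k$ is decreasing, summation by parts bounds the contribution of the terms with $k>q$ by $\pi/((q+1)\theta)\leq\pi$.
\end{proof}

\section{Tightness of the Averaging Lemma}\label{app:tight}

For unit vectors, Lemma~\ref{lem:hilbert} finds an earlier and a later average at distance $O(1/\log m)$. The standard binary tree example shows that no other choice of coefficients improves this order.

\begin{proposition}
For every $r\geq1$ there are unit vectors $z_1,\dots,z_{2^r}$ such that, for every $2\leq j\leq2^r$, the convex hulls of $\{z_i:i<j\}$ and $\{z_i:i\geq j\}$ are at distance at least $1/r$.
\end{proposition}

\begin{proof}
Number the leaves of a complete binary tree of depth $r$ from left to right. Let $P_i$ be the set of the $r$ non-root nodes on the path to leaf $i$. Let $S_j$ be the set of left siblings of nodes in $P_j$. Define $z_i$ and $\zeta_j$ as the indicator vectors of $P_i$ and $S_j$, divided by $\sqrt r$. Then $\|z_i\|=1$ and $\|\zeta_j\|\leq1$. The sets $P_i$ and $S_j$ share exactly one node if $i<j$, and none otherwise. So the inner product with $\zeta_j$ equals $1/r$ on the first hull and $0$ on the second.
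\end{proof}

\end{document}
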